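# Local solvability of homogeneous second order operators on the Heisenberg group: the complete classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all locally solvable operators $\sum a_{jk}V_jV_k+i\alpha U$ on the Heisenberg group $\mathbb H_n$, for arbitrary complex $a_{jk},\alpha$ and every $n$. We also determine exactly which quadratic forms occur as the Hessian of a locally solvable differential operator at a double characteristic. The proofs rest on a necessary and sufficient quasimode criterion, valid for homogeneous left-invariant operators of any order.

## 1. Introduction

A differential operator $L$ is *locally solvable* at a point if that point has a neighbourhood $\Omega$ such that $Lu=f$ has a solution $u\in\mathcal D'(\Omega)$ for every $f\in C_c^\infty(\Omega)$. For operators of principal type this is decided by the Nirenberg–Treves condition (P). The basic models with double characteristics are the following.

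Let $X_j,Y_j,U$ be the standard left-invariant vector fields on $\mathbb H_n$, with $[X_j,Y_k]=\delta_{jk}U$. Let $Q=A+iB$ be a complex quadratic form on $\mathbb R^{2n}_{x,\xi}$, with $A,B$ real. Define $L_Q$ by substituting $X_j$ for $\xi_j$ and $Y_j$ for $x_j$ in $Q$ and symmetrizing. The operators
$$L_{Q,\alpha}=L_Q+i\alpha U,\qquad \alpha\in\mathbb C,$$
are exactly the left-invariant operators that are homogeneous of degree 2. The problem is to decide which of them are locally solvable; see [M3, §4].

### Previous results

- Müller and Ricci [MR1] solved the case of real $Q$.
- Special complex families were treated in [DPR], [MPR], [MZ], and the cone condition $|B|\le CA$ in [MR2].
- The most general sufficient conditions are due to Müller [M2]. They assume $A\ge0$ and further hypotheses on the Jordan structure of the Hamilton map.
- The most general necessary condition is also Müller's [M1]. It gives nonsolvability when no $\operatorname{Re}(e^{i\theta}Q)$ is semidefinite and $A,B,\{A,B\}$ are independent, under rank hypotheses. The real pencil of $A,B$ must have minimal rank $\ge3$ and maximal rank $\ge17$, or else minimal rank 2, maximal rank $\ge9$ and symplectic common radical.
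- Exceptional solvable operators were found on $\mathbb H_2$ by Karadzhov and Müller [KM], and on $\mathbb H_3$ by Müller and Peloso [MP].

These exceptions led to the view, expressed in [M1], that there is "little hope for a complete characterization". We give one for the operators $L_{Q,\alpha}$.

### Results

We use the Poisson bracket with $\{\xi_j,x_k\}=\delta_{jk}$. Call $Q$ *equivalent* to $cQ\circ\kappa$ whenever $c\in\mathbb C\setminus0$ and $\kappa$ is a real linear symplectic map.

**Definition.** A form is *admissible* if it is equivalent to a form $Q=A+iB$ of one of the following types.

- **(D)** $A\ge0$.
- **(C)** $\{A,B\}\in\mathbb RA+\mathbb RB$.
- **(L)** $B=y\ell$, where $y,\ell$ are real linear forms, $\{A,y\}=\{\ell,y\}=0$, and $A\ge0$ on $\{\ell=0\}$.
- **(V1)** $Q=w_1w_2+d\,\bar w_1\bar w_2$, where $|d|<1$, the linear forms $w_1,w_2,\bar w_1,\bar w_2$ are independent, and $\{w_j,\bar w_j\}=0$.
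- **(V2)** $Q=\tau x_1\xi_1+x_1y_1+\xi_1y_2$, where $\tau\notin\mathbb R$ and $y_1,y_2$ are nonzero real linear forms in the variables other than $x_1,\xi_1$.

**Theorem A.** *Let $L$ be any differential operator with smooth coefficients that is locally solvable at $x_0$. Suppose its principal symbol satisfies $p(z_0+z)=Q(z)+O(|z|^3)$ at $z_0=(x_0,\xi_0)$, $\xi_0\ne0$, with $Q$ quadratic. Then $Q$ is admissible. Conversely, every admissible form arises in this way, after adding variables on which it does not depend.*

Let $E$ be the space of complex linear forms on $\mathbb R^{2n}$. For $\ell,m\in E$ put
$$F_Q\ell=-i\{Q,\ell\},\qquad (\ell|m)=-i\{\ell,\bar m\}.$$
The form $(\cdot|\cdot)$ is Hermitian of signature $(n,n)$. With $\mathbb N=\{0,1,\dots\}$ and $\lambda\in\mathbb C^n$, put
$$\mathcal E(\lambda)=\Big\{\alpha\in\mathbb C:\ \inf_{k\in\mathbb N^n}(1+|k|)^J\Big|\alpha-\sum(2k_j+1)\lambda_j\Big|=0\ \text{ for all }J\Big\}.$$

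**Theorem B.** *If $Q$ is not admissible, then $L_Q$ plus any first order operator is nowhere locally solvable. If $Q$ is admissible, then*
$$L_{Q,\alpha}\text{ is locally solvable}\iff \alpha\notin\Sigma(Q)\ \text{ and }\ -\bar\alpha\notin\Sigma(\bar Q).\tag{1}$$
*Here $\Sigma(cQ\circ\kappa)=c\,\Sigma(Q)$, and $\Sigma(Q)$ is given by the following rules.*

**Rule 1.** *Let $\{A,B\}=0$. If $Q=\sum\lambda_j(x_j^2+\xi_j^2)$ in some symplectic coordinates, then $\Sigma(Q)=\mathcal E(\lambda)$. Otherwise $\Sigma(Q)=\emptyset$. (For $n=0$ this means $\Sigma(0)=\{0\}$.)*

**Rule 2.** *Let $A\ge0$. Let $-2\lambda_1,\dots,-2\lambda_r$ be the eigenvalues of $F_Q$ with negative real part, with multiplicity, and let $\Lambda$ be the sum of their generalized eigenspaces. If $(\cdot|\cdot)$ is not positive definite on $\Lambda$, then $\Sigma(Q)=\emptyset$.*

*Otherwise let $Q'=A'+iB'$ be the restriction of $Q$ to the symplectic space of common real zeros of $\Lambda$. Let $W$ be the smallest $\{B',\cdot\}$-invariant space of linear forms containing the first derivatives of $A'$. Then*
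$$\Sigma(Q)=\begin{cases}\{\sum(2k_j+1)\lambda_j:k\in\mathbb N^r\}+\Sigma(iB')&\text{if }A'=0,\\ \emptyset&\text{if }A'\ne0\text{ and }\{B',\cdot\}|_W\text{ is semisimple},\\ \{\operatorname{Re}\alpha>\sum\operatorname{Re}\lambda_j\}&\text{otherwise.}\end{cases}$$

**Rule 3.** *Let $Q$ be of type (L) and not equivalent to a form of type (D) or (C). Suppose that $F_A$ has a Jordan block of size 4. Then $\Sigma(Q)=\mathbb C\setminus(-\infty,\nu]$, where $2\nu$ is the sum of the positive eigenvalues of $F_A$.*

**Rule 4.** *If $Q$ is admissible and not equivalent to a form covered by Rules 1–3, then $\Sigma(Q)=\emptyset$.*

So the dependence on $\alpha$ is not only through discrete or Diophantine exceptional sets:

| $L_Q$ | $L_{Q,\alpha}$ is locally solvable exactly when |
|---|---|
| $X_1^2+iY_1X_2+X_3^2+Y_3^2$ | $-1\le\operatorname{Re}\alpha\le1$ |
| $X_1^2+iY_1X_2+Y_3^2+i(X_3Y_3+Y_3X_3)$ | $\operatorname{Re}\alpha\le1$ |
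| $X_1^2+Y_1(X_2+iX_3)+X_4^2+Y_4^2$ | $\alpha\in[-1,1]$ |
| $X_1^2+Y_1(X_2+iX_3)$ | $\alpha=0$ |

The condition $\alpha\in[-\nu,\nu]$ produced by Rule 3 has the form of the Ivrii–Petkov–Hörmander condition for the hyperbolic Cauchy problem.

We note two further consequences.

(i) *The thresholds 17 and 9 in [M1, Theorem 1.2] can both be replaced by 5.* In types (V1) and (V2) all members of the pencil have rank at most 4. In type (L), with $B$ indefinite, $B$ has rank 2, and the Hamilton vector $H_y$ both lies in the common radical and is symplectically orthogonal to it. The forms $(x_1+ix_2)(\xi_1+i\xi_2)$ and $ix_1\xi_1+x_1\xi_2+x_2\xi_1$ show that 5 is optimal.

(ii) Example 2.3 of [M2], left open there for $|\operatorname{Re}\alpha|\ge1$, is
$$Q=(x_1+\xi_3)^2+x_3^2+2i(\xi_1x_2-\xi_2x_1-x_2x_3).$$
Here $\Lambda=\mathbb C(x_3+i\xi_3-ix_2)$ and $Q'=(x_1+x_2)^2+2i(\xi_1x_2-\xi_2x_1)$, and $\bar Q$ is equivalent to $Q$. By Rule 2 the operator is solvable for all $\alpha$.

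For admissible $Q$ we do not treat non-homogeneous lower order terms.

## 2. The quasimode criterion

Let $\mathcal S=\mathcal S(\mathbb R^n)$, $D=-i\partial$ and $\mathcal H=|x|^2+|D|^2$. Write $\|\cdot\|$ for the $L^2$ norm.

A family $(u_h)_{0<h<1}$ in $\mathcal S$ is *moderate* if each Schwartz seminorm of $u_h$ is $O(h^{-C})$ for some $C$, and *negligible* if each is $O(h^\infty)$. No regularity in $h$ is required, and a family defined along a sequence $h\to0$ is extended by zero. Since $\|\mathcal H^ku\|^2\le\|u\|\,\|\mathcal H^{2k}u\|$, a moderate family with $\|u_h\|=O(h^\infty)$ is negligible.

Let $\mathcal M$ be the space of moderate families modulo negligible ones. A *quasimode* of a differential operator $P$ with polynomial coefficients is a nonzero $u\in\mathcal M$ with $Pu=0$. Passing to a sequence on which $\|u_h\|\ge h^C$, we can always normalize it so that $\|u_h\|=1$.

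The Schrödinger representations $\pi_\lambda$, $\lambda\neq0$, are given by
$$X_j\mapsto|\lambda|^{1/2}\partial_j,\qquad Y_j\mapsto i(\operatorname{sgn}\lambda)|\lambda|^{1/2}x_j,\qquad U\mapsto i\lambda.$$

**Theorem C.** *A homogeneous left-invariant differential operator $L$ on $\mathbb H_n$, of any degree $m$, is locally solvable if and only if neither of the operators $P_\pm=\pi_{\pm1}(L^*)$ has a quasimode.*

Necessity is essentially the criterion of Corwin–Rothschild and Müller [CR], [M3, Theorem 2.6]. The point is the converse. (Corwin [C] characterized the existence of a tempered fundamental solution.)

*Proof.* Let $L$ be locally solvable. By [M3, Theorem 2.6] there are continuous seminorms $q_1,q_2$ on $\mathcal S(\mathbb H_n)$ with $|f(0)|^2\le q_1(f)\,q_2(L^*f)$. If $u$ is a normalized quasimode of $P_\pm$, put
$$f_h(g)=\int\chi(\lambda)\langle\pi_{\pm\lambda}(g)u_h,u_h\rangle\,d\lambda,\qquad\chi\in C_c^\infty(1,2),\quad\int\chi=1.$$
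This formula defines a continuous sesquilinear map $\mathcal S\times\mathcal S\to\mathcal S(\mathbb H_n)$. So $f_h$ is moderate and $L^*f_h$ is negligible, while $f_h(0)=1$. This is a contradiction.

Conversely, suppose that $P=P_\pm$ has no quasimode. Then $\|u\|^2\le C\|Pu\|\,\|\mathcal H^ku\|$ on $\mathcal S$ for some $k$ and $C$. Otherwise there are unit vectors $u_k$ with $\|Pu_k\|\,\|\mathcal H^ku_k\|\le k^{-k}$. Put $h_k^{-1}=k\|\mathcal H^ku_k\|^{1/k}$. Then $\|Pu_k\|\le h_k^k$ and $\|\mathcal H^su_k\|\le h_k^{-s}$ for $s\le k$, which gives a quasimode. Consequently
$$\|u\|^2\le CM^2\|P_\pm u\|^2+M^{-2}\|\mathcal H^ku\|^2\qquad(u\in\mathcal S,\ M>0).\tag{2}$$

Fix a bounded open set $\Omega\subset\mathbb H_n$. For $\phi\in C_c^\infty(\Omega)$ let $T=\int\phi(g)\pi_\lambda(g)^*dg$. If $\phi^\lambda(z)$ is the Fourier transform of $\phi$ in the central variable, then $\|T\|_{HS}^2=c|\lambda|^{-n}\int|\phi^\lambda|^2dz$. Commuting $T$ with $x_j$ or $D_j$ multiplies $\phi$ by $\pm|\lambda|^{1/2}$ times a coordinate of $z$, and these coordinates are bounded on $\Omega$. Moving $\mathcal H^k$ through $T$ therefore gives
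$$\|\mathcal H^kT\mathcal H^{-k}\|_{HS}\le C_\Omega(1+|\lambda|)^k\|T\|_{HS}.\tag{3}$$

Let $e_j$ be the Hermite basis, with $\mathcal He_j=\varepsilon_je_j$. Apply (2) to $u=Te_j$, with $\pm=\operatorname{sgn}\lambda$ and $M=M_0(1+|\lambda|)^k\varepsilon_j^k$, and sum over $j$. For large $M_0$, (3) allows us to absorb the last term, and we obtain
$$\|T\|_{HS}\le C(1+|\lambda|)^k\|P_\pm T\mathcal H^k\|_{HS}.$$
Now $|\lambda|^{k+m/2}P_\pm T\mathcal H^k$ is the group Fourier transform of $\tilde\Delta^kL^*\phi$, where $\tilde\Delta$ is the positive right-invariant sub-Laplacian. The Poincaré inequality and the Plancherel theorem give, for some $s$,
$$\|\phi\|\le C\|U^{k+m}\phi\|\le C'\|L^*\phi\|_{H^s}.$$
By the Hahn–Banach theorem, $Lu=f$ is solvable in $\Omega$ for every $f\in L^2(\Omega)$. ∎

Let $Q^w$ be the Weyl quantization of $Q$. We **define** $\Sigma(Q)$ to be the set of eigenvalues of $Q^w$ on $\mathcal M$. Metaplectic invariance gives $\Sigma(cQ\circ\kappa)=c\,\Sigma(Q)$. We have $\pi_1(L_{Q,\alpha}^*)=-(\bar Q^w+\bar\alpha)$, and complex conjugation of functions turns $\pi_{-1}(L^*_{Q,\alpha})$ into $-(Q^w-\alpha)$. So Theorem C proves (1), for every $Q$.

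### Tools for computing $\Sigma(Q)$

We identify linear forms with their quantizations. Then $[Q^w,\ell]=F_Q\ell$ and $[\ell,m^*]=(\ell|m)$. Write
$$F_Q=N+K,\qquad N=-i\{A,\cdot\},\qquad K=\{B,\cdot\}.$$
With respect to $(\cdot|\cdot)$, $N$ is self-adjoint and $K$ is skew-adjoint. Moreover $(N\ell|\ell)=-2A(H_\ell,\overline{H_\ell})$. Hence
$$A\ge0\iff\operatorname{Re}(F_Q\ell|\ell)=(N\ell|\ell)\le0\ \text{ for all }\ell,\tag{4}$$
and in that case $(N\ell|\ell)=0$ forces $N\ell=0$.

**Lemma 1.** *The following operators are injective on $\mathcal M$:*

*(a) every nonzero polynomial in independent commuting real linear forms;*

*(b) every $\ell\in E\setminus0$ with $(\ell|\ell)\le0$.*

*Proof.* (a) We may assume that the polynomial is $g(x)$. If $gu=0$ and $g_j=\partial_jg$, then $g_ju=-g\,\partial_ju$ in $\mathcal M$. So $\|g_ju\|^2\le\|gu\|\,\|g_j\partial_ju\|+O(h^\infty)$, and $g_ju=0$. Now induct on the degree.

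(b) We have $\|\ell u\|^2=\|\ell^*u\|^2-(\ell|\ell)\|u\|^2$. So $\ell u=0$ implies $\ell^*u=0$. Apply (a) to $\operatorname{Re}\ell$ or $\operatorname{Im}\ell$. ∎

Independent real linear forms $c=(c_1,\dots,c_d)$ are *parameters* of $Q$ if they Poisson-commute with each other and with $Q$. We take them as position variables. Then $Q^w$ acts for each fixed $c$ as an operator $Q_c^w$ in the other variables.

**Lemma 2.** *Let $\alpha\in\Sigma(Q)$ and let $g(c)$ be a nonzero polynomial in the parameters. Along a sequence $h\to0$ there are points $c_h$ with $|c_h|+|g(c_h)|^{-1}\le h^{-C}$, and moderate unit vectors $v_h$ such that $(Q^w_{c_h}-\alpha)v_h$ is negligible.*

*Proof.* Let $u$ be a quasimode. By Lemma 1, $\|gu_h\|\ge h^{C_1}$ along a sequence. For large $C_2$, the region $|c|>h^{-C_2}$ contributes less than half of this norm. So there is $c_h$ with $|c_h|\le h^{-C_2}$ and $|g(c_h)|\,\|u_h(c_h,\cdot)\|\ge h^{C_3}$. Both factors are bounded above by powers of $1/h$, hence both are bounded below by powers of $h$. Normalize $u_h(c_h,\cdot)$. ∎

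## 3. The algebraic dichotomy

**Proposition 3.** *A form that is not admissible is equivalent to a form $Q$ with one of the following properties:*

- **(O1)** *$B$ takes both signs on a null bicharacteristic of $A$;*
- **(O2)** *$Q=(\xi_1-\tau_1x_1)(\xi_1-\tau_2x_1)$ with $\operatorname{Im}\tau_1\operatorname{Im}\tau_2>0$.*

We use three classical facts about real quadratic forms.

- The joint range of two forms is convex [D].
- In dimension at least 3, two forms without a common nonzero zero have a definite linear combination [Ca].
- A form that vanishes on the zero set of an indefinite form is a multiple of it (see [M1, Lemma 3.1]).

**Lemma 4.** *Let $Q=A+iB$ map $\mathbb R^d$ onto $\mathbb C$, and suppose that every nonzero element of $\mathbb CA+\mathbb CB$ has rank at least 3. Then every real quadratic form $G$ that vanishes on $Z=Q^{-1}(0)\subset\mathbb R^d$ is a linear combination of $A$ and $B$.*

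*Proof.* Every nonzero real member of the pencil is indefinite, and no nonzero member vanishes on a complex hyperplane.

*Step 1: $Z$ has a point where $dA\wedge dB\ne0$.* By [Ca] there is $e\in Z$ outside the common radical. If $dA\wedge dB=0$ at $e$, change the basis of the real pencil so that $dB(e)=0$ and $\ell:=dA(e)\ne0$. Since $B$ is indefinite, it has a zero $z$ with $dB(z)\ne0$ and $\ell(z)\ne0$. For suitable $t$ we have $A(z+te)=A(z)+t\ell(z)=0$. At this point $B=0$, $dB\ne0$ and $\partial_eB=0\ne\partial_eA$.

*Step 2.* The equations $A=B=0$ define a complete intersection $X\subset\mathbb P^{d-1}(\mathbb C)$ of codimension 2 and degree 4. Let $X_0$ be its component through the point of Step 1. It has multiplicity one and is invariant under conjugation. Its real points are Zariski dense, so $G$ vanishes on it.

If $X=X_0$, the ideal $(A,B)$ is unmixed and generically reduced, hence prime, and we are done. If $\deg X_0=2$, then $X_0$ is an irreducible quadric in a hyperplane. On that hyperplane $A$ and $B$ are proportional, which is excluded. If $\deg X_0$ is 1 or 3, then $X$ has a real linear component $\{\ell_1=\ell_2=0\}$.

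*Step 3.* In this last case write
$$A=\ell_1a_1+\ell_2a_2,\qquad B=\ell_1b_1+\ell_2b_2,\qquad G=\ell_1g_1+\ell_2g_2$$
with real linear forms. For $s\in\mathbb C^2\setminus0$ put $\ell_s=s_1\ell_2-s_2\ell_1$ and $a_s=s_1a_1+s_2a_2$, and define $b_s,g_s$ like $a_s$. On $\{\ell_s=0\}$ we have $(\ell_1,\ell_2)=m_s\cdot s$ for a linear form $m_s$, and
$$(A,B,G)=m_s\cdot(a_s,b_s,g_s).$$
In particular $\ell_s,a_s,b_s$ are independent for every $s\ne0$.

If $\ell_1$ were in their span for all $s$, its coefficients would be holomorphic on $\mathbb C^2\setminus0$ and homogeneous of degree $-1$, hence zero. This is absurd. So, for generic real $s$, the form $m_s$ is not identically zero on the real subspace $\{\ell_s=a_s=b_s=0\}\subset Z$. Therefore $g_s$ vanishes there.

It follows that $g_s\wedge\ell_s\wedge a_s\wedge b_s=0$ for all complex $s$. Thus $g_s=\beta a_s+\gamma b_s+\delta\ell_s$. The coefficients are holomorphic and homogeneous of degree 0, hence constant. Then $G-\beta A-\gamma B$ vanishes on every hyperplane $\{\ell_s=0\}$, so it is zero. ∎

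*Proof of Proposition 3.* We may assume that no form equivalent to $Q$ satisfies (D) or (O1). By [D], $Q$ is onto $\mathbb C$. Also $\{A,B\}=0$ on $Z=Q^{-1}(0)$. If Lemma 4 applies, then $Q$ is of type (C). So assume that the complex pencil has a nonzero member of rank at most 2.

**Case 1: no nonzero real member has rank at most 2.** The pencil is then spanned by a product $w_1w_2$ of linear forms and its conjugate. Since $Q$ is onto, we can normalize it to $Q=w_1w_2+d\,\bar w_1\bar w_2$ with $|d|<1$. The four linear forms are independent, because a real pencil in three variables has a singular member. On $\{w_1=0\}\subset Z$, the bracket $\{A,B\}$ is a nonzero multiple of $|w_2|^2\{w_1,\bar w_1\}$. So $\{w_1,\bar w_1\}=0$, and likewise for $w_2$. This is (V1).

**Case 2: some nonzero real member has rank at most 2.** After multiplying $Q$ by a constant, $B=\ell_1\ell_2$ with $\ell_1,\ell_2$ real and independent. Let $A_j$ be the restriction of $A$ to $\{\ell_j=0\}$. Then
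$$A_j\text{ indefinite}\ \Longrightarrow\ \{A,B\}=c_jA\ \text{ on }\{\ell_j=0\}\text{ for some }c_j\in\mathbb R.\tag{5}$$

*(a) Both $A_j$ are semidefinite.* Since $Q$ is onto, they are nonzero and have opposite signs. So $A=0$ on $\{\ell_1=\ell_2=0\}$, and it follows that
$$Q=a\ell_1^2+b\ell_2^2+\tau\ell_1\ell_2,\qquad ab<0,\quad\tau\notin\mathbb R.$$
If $\{\ell_1,\ell_2\}=0$, this is type (C). Otherwise, note that this binary form has no nonzero real zero and has winding number $\pm2$. So it is equivalent to (O2).

In the remaining cases we may assume that $A_2$ is indefinite.

*(b) $\{\ell_1,\ell_2\}=0$.* By (5), $\ell_1\{A,\ell_2\}=c_2A$ on $\{\ell_2=0\}$. If $c_2\neq0$, then $A=\ell_1m+\ell_2m'$ for linear forms $m,m'$. Then $\{A,\ell_2\}\in\operatorname{span}(\ell_1,\ell_2)$, so $A_2$ is a multiple of $\ell_1^2$, a contradiction. Hence $c_2=0$ and $\{A,\ell_2\}=\gamma\ell_2$.

If $A_1$ is also indefinite, the same holds for $\ell_1$. Then $\{A,B\}\in\mathbb RB$, which is type (C).

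Otherwise we may assume $A_1\ge0$. The vector $H_{\ell_2}$ is tangent to both hyperplanes, and in its direction $A$ is affine with slope $-\gamma\ell_2$. So $A_1\ge0$ forces $\gamma=0$. This is (L), with $y=\ell_2$ and $\ell=\ell_1$.

*(c) $\{\ell_1,\ell_2\}\ne0$.* Take a canonical pair $x,\xi$ proportional to $\ell_1,\ell_2$. Write
$$Q=\tau x\xi+ax^2+b\xi^2+xy_1+\xi y_2+A'.$$
Here $\tau\notin\mathbb R$, the numbers $a,b$ are real, and $y_1,y_2,A'$ are real forms in the other variables. Then (5) says
$$x(2ax+y_1)=c\,(ax^2+xy_1+A').$$
The analogous identity in $\xi,b,y_2$ holds if $A_1$ is indefinite.

If $c=0$, then $a=0$, $y_1=0$, and $A'$ is indefinite. The second identity gives $b=0$ and $y_2=0$. So $\{A,B\}=0$.

If $c\ne0$, then $A'=0$, hence $y_1\ne0$, hence $c=1$ and $a=0$. There are three possibilities.

- If $y_2\ne0$, then $A_1$ is indefinite and $b=0$. This is (V2).
- If $y_2=0$ and $b=0$, then $\{A,B\}$ is a multiple of $xy_1$. This is (C).
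- If $y_2=0$ and $b\neq0$, take the null bicharacteristic of $A$ through a point with $x=\xi=0$, $y_1=1$. It is locally parametrized by $\xi$, and $x=-b\xi^2/(1+\xi\operatorname{Re}\tau)$ along it. So $B=(\operatorname{Im}\tau)x\xi$ changes sign. This is (O1), which was excluded. ∎

## 4. The two obstructions

**Proposition 5.** *Suppose that the Hessian $Q$ of the principal symbol $p$ of $L$ at a double characteristic $z_0=(x_0,\xi_0)$ is equivalent to a form satisfying (O1) or (O2). Then $L$ is not locally solvable at $x_0$.*

*Proof.* (O1). We rescale as in [M1, §4]. After multiplying $L$ by a constant, $B$ has opposite signs at the ends of a null bicharacteristic arc of $A$. On this arc $dA\neq0$. Since $\varepsilon^{-2}p(z_0+\varepsilon z)\to Q(z)$ in $C^\infty_{\rm loc}$, there are null bicharacteristic arcs of $\operatorname{Re}p$, arbitrarily close to $z_0$, on which $\operatorname{Im}p$ takes both signs. So (P) fails over every neighbourhood of $x_0$. By the Moyer–Hörmander theorem [H, Corollary 26.4.8 and §26.5], which needs no principal type hypothesis, $L$ is not solvable at $x_0$.

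(O2). Let $L$ have order $m$ on $\mathbb R^d$, and let $x_0=0$. Conjugate $\varepsilon^{2m-2}L^*$ by $e^{ix\cdot\xi_0/\varepsilon^2}$ and pass to the variable $x/\varepsilon$. Taylor's formula gives an asymptotic expansion $\sum\varepsilon^jP_j$, where the $P_j$ have polynomial coefficients and $P_0=\bar Q^w+\text{const}$.

Replacing $\xi_0$ by $-\xi_0$ replaces $Q$ by $\pm Q(x,-\xi)$, which reverses the common sign of the $\operatorname{Im}\tau_j$. So, after a metaplectic conjugation, we may assume
$$P_0=c(D_1-\tau_1x_1)(D_1-\tau_2x_1)+c',\qquad\operatorname{Im}\tau_j>0.$$
On $\mathcal S(\mathbb R)$ this operator is globally elliptic, and it has index 2 because each factor has index 1 (see [S, Chapter IV]). Its kernel has dimension at most 2. So it is surjective and not injective. The same holds on the algebraic tensor product $\mathcal S(\mathbb R)\otimes\mathcal S(\mathbb R^{d-1})$, which all $P_j$ preserve.

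We can therefore solve $\sum_{i\le j}P_iu_{j-i}=0$ recursively, with $u_j\in\mathcal S$ and $u_0\ne0$. Undo the metaplectic conjugation, take a cutoff $\chi$ equal to 1 near 0, and put
$$\phi_\varepsilon=\chi(x)e^{ix\cdot\xi_0/\varepsilon^2}\sum_{j<J}\varepsilon^ju_j(x/\varepsilon).$$
Then $\|\phi_\varepsilon\|^2\simeq\varepsilon^d$, $\|\phi_\varepsilon\|_{C^k}=O(\varepsilon^{-2k})$ and $\|L^*\phi_\varepsilon\|_{C^k}=O(\varepsilon^{J-2m-2k})$. Local solvability implies Hörmander's inequality $\|\phi\|^2\le C\|\phi\|_{C^k}\|L^*\phi\|_{C^k}$ for some $k$ and all $\phi$ supported near 0 (see [M3, Basic Lemma 2.4]). This fails for large $J$. ∎

Propositions 3 and 5 prove the first assertion of Theorem A.

Over any point of $\mathbb H_n$, consider the covector where the symbols of $X_j,Y_j$ vanish and that of $-iU$ equals 1. There the Hessian of $L_Q$ is equivalent to $Q$, with extra variables on which it does not depend. Such variables do not affect (O1) or (O2). This proves the first assertion of Theorem B.

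## 5. Types (C) and (D)

### Proof of Rule 1

Let $\{A,B\}=0$, and let $u$ be a quasimode with eigenvalue $\alpha=a+ib$. Since
$$\|(Q^w-\alpha)u\|^2=\|(A^w-a)u\|^2+\|(B^w-b)u\|^2,\tag{6}$$
we have $A^wu=au$.

Suppose $F_A\ell=\gamma\ell$ with $\ell\neq0$ and $\gamma\notin\mathbb R$. Then $(\ell|\ell)=0$. By Lemma 1, $\ell u$ is a quasimode of the symmetric operator $A^w$ with the nonreal eigenvalue $a+\gamma$. This is impossible.

Suppose next that $\gamma$ is real, $(F_A-\gamma)m=\ell\ne0$ and $(F_A-\gamma)\ell=0$. Again $(\ell|\ell)=0$. With $P=A^w-a-\gamma$ we have $Pmu=\ell u$ and $P\ell u=0$. So $\|\ell u\|^2=\langle mu,P\ell u\rangle+O(h^\infty)=O(h^\infty)$, contradicting Lemma 1.

Thus $F_A$, and likewise $F_B$, is diagonalizable with real eigenvalues. The Hamilton flows of $A$ and $B$ therefore lie in a compact torus of the symplectic group. Conjugating it into the standard maximal torus gives $Q=\sum\lambda_j(x_j^2+\xi_j^2)$.

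For such $Q$, the Hermite functions are eigenfunctions with eigenvalues $\sum(2k_j+1)\lambda_j$. If $\alpha\notin\mathcal E(\lambda)$, then $\|u\|\le C\|\mathcal H^J(Q^w-\alpha)u\|$ for some $J$, so there is no quasimode. If $\alpha\in\mathcal E(\lambda)$, choose for each $J$ an index $k$ such that
$$\Big|\alpha-\sum(2k_j+1)\lambda_j\Big|\le h^J,\qquad h^{-1}=J(1+|k|).$$
The corresponding Hermite functions form a quasimode. ∎

### Removing the annihilation operators

Define $\lambda_j$ and $\Lambda$ as in Rule 2, now for arbitrary $Q$. The elements of $\Lambda$ commute with each other, since $F_Q$ is skew for the Poisson bracket. Call $\Lambda$ *positive* if $(\cdot|\cdot)$ is positive definite on it.

The next reduction is a counterpart of the integration by parts of Beals and Greiner, as used in [M2]. We restrict $Q$ to a real symplectic subspace, which preserves the condition $A\ge0$.

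**Proposition 6.** *(a) If $\Sigma(Q)$ is nonempty and lies in $\{\operatorname{Re}\alpha\ge0\}$, then $\Lambda$ is positive.*

*(b) If $A\ge0$ and $\Lambda$ is positive, then $F_{Q'}$ has purely imaginary spectrum and*
$$\Sigma(Q)=\Big\{\sum(2k_j+1)\lambda_j:k\in\mathbb N^r\Big\}+\Sigma(Q').$$

*Proof.* (a) Let $u$ be a quasimode with eigenvalue $\alpha$. Let $\Lambda^ku\subset\mathcal M$ be the span of all $\ell_1\cdots\ell_ku$ with $\ell_i\in\Lambda$. This space is finite-dimensional and $Q^w$-invariant. The eigenvalues of $Q^w$ on it have the form $\alpha-2\sum k_j\lambda_j$ with $\sum k_j=k$. Hence $\Lambda^ku=0$ for large $k$. So no element of $\Lambda$ is injective on $\mathcal M$, and $\Lambda$ is positive by Lemma 1.

(b) Since $A^w\ge0$, we have $\Sigma(Q)\subset\{\operatorname{Re}\alpha\ge0\}$. In suitable symplectic coordinates, an orthonormal basis of $\Lambda$ is $a_j=(x_j+i\xi_j)/\sqrt2$, $j\le r$. Invariance of $\Lambda$ means that $\partial Q/\partial\bar a_j\in\Lambda$. So $Q=Q'+\sum m_ja_j$ with $m_j\in E$, where $Q'$ depends only on the remaining variables. Since $\sum[m_j,a_j]=\operatorname{tr}F_Q|_\Lambda=-2\sum\lambda_j$, we get
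$$Q^w=Q'^w+\sum\lambda_j+\sum m_ja_j.\tag{7}$$
Thus $F_{Q'}$ is the map induced by $F_Q$ on the symplectic orthogonal of $\Lambda$, modulo $\Lambda$. Its spectrum is imaginary.

Given a quasimode $u$, take an eigenvector $v$ of $Q^w$ in the last nonzero space $\Lambda^ku$. Then $a_jv=0$ for all $j$. So $v=\phi_0\otimes v'$ in $\mathcal M$, where $\phi_0$ is the Gaussian in $x_1,\dots,x_r$. Now (7) gives the inclusion $\subset$.

Conversely, (7) gives $\sum\lambda_j+\Sigma(Q')\subset\Sigma(Q)$. The spectrum of $F_Q$ is symmetric about 0, so there are $b_j\ne0$ with $F_Qb_j=2\lambda_jb_j$. By (4), $(b_j|b_j)\le0$, so $b_j$ is injective on $\mathcal M$. Hence $\Sigma(Q)+2\lambda_j\subset\Sigma(Q)$. ∎

### Imaginary spectrum

Rule 2 follows from Proposition 6 and the next proposition, applied to $Q'$.

**Proposition 7.** *Let $A\ge0$, $A\ne0$, and let $F_Q$ have imaginary spectrum. Let $W\subset E$ be the smallest $K$-invariant space containing the range of $N$. Then $\Sigma(Q)=\emptyset$ if $K|_W$ is semisimple, and $\Sigma(Q)=\{\operatorname{Re}\alpha>0\}$ otherwise.*

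*Proof. Step 1: structure.* The orthogonal space $W^\perp$ is the largest $K$-invariant subspace of $\ker N$. It corresponds to the singular space of Hitrik and Pravda-Starov [HP]. Both $W$ and $W^\perp$ are $F_Q$-invariant.

We claim that $W\subset W^\perp$. If not, there are $\ell\in W\setminus W^\perp$ and $\mu\in\mathbb R$ with $F_Q\ell-i\mu\ell\in W\cap W^\perp$. Then $\operatorname{Re}(F_Q\ell|\ell)=0$, so $N\ell=0$. Hence $\mathbb C\ell+W^\perp$ is a larger $K$-invariant subspace of $\ker N$, a contradiction.

So $W$ is spanned by commuting real forms $y=(y_1,\dots,y_d)$. We take them as position variables and write $x=(y,x')$, $\xi=(\eta,\xi')$. Then
$$A=A(y),\qquad B=My\cdot\eta+B_1(y,x',\xi'),$$
where $Ky=My$. The maps $K$ and $F_Q$ agree on $W$ and on $E/W$. So $K$ has imaginary spectrum, $\operatorname{tr}M=0$, and $e^{-itB^w}$ grows at most polynomially on $\mathcal S$. Put
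$$A_t(y)=\int_0^tA(e^{sM}y)\,ds,\qquad S(t)=e^{-itB^w}e^{-A_t(y)}.$$
For $t\ge0$ this is a contraction semigroup, with $S'=-Q^wS=-SQ^w$ on $\mathcal S$. For $t<0$, $S(t)$ is defined on functions with compact support in $y$. It maps the fibre $L^2(dx')$ over $y$ to the fibre over $e^{tM}y$, by $e^{-A_t(y)}$ times a unitary map. The form $A_1$ is positive definite, because $A_1(y)=0$ implies that all elements of $W$ vanish at $y$.

*Step 2: $\operatorname{Re}\alpha\le0$.* A normalized quasimode has $\langle Au,u\rangle=\operatorname{Re}\alpha+O(h^\infty)$. If $\operatorname{Re}\alpha\le0$, this forces $A(y)u=0$, contradicting Lemma 1.

*Step 3: $M$ semisimple.* Write $A=\tilde A+\{B,R\}$, where $\tilde A,R$ are real quadratic forms in $y$ and $\{B,\tilde A\}=0$. The form $\tilde A$ is the time average of $A(e^{tM}y)$, so it is positive definite.

A normalized quasimode satisfies $\|e^{-A_1}u\|=\|S(1)u\|\to e^{-\operatorname{Re}\alpha}$. So its mass on some fixed compact set of $y$'s is bounded below. For suitable $\chi\in C_c^\infty(\mathbb R)$, it follows that $v=\chi(\tilde A)e^Ru$ is a quasimode of
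$$e^R(Q^w-\alpha)e^{-R}=\tilde A+iB^w-\alpha.$$
By (6), $(\tilde A(y)-\operatorname{Re}\alpha)v=0$. This contradicts Lemma 1.

*Step 4: $M$ not semisimple and $\operatorname{Re}\alpha>0$.* Let $M=M_s+M_n$ be the Jordan decomposition, and choose a Euclidean norm invariant under $e^{tM_s}$. Choose $y_*$ with $M_n^2y_*=0$, $|M_ny_*|=1$ and $y_*\perp M_ny_*$. For $y_0=hy_*$ we have
$$|e^{tM}y_0|^2=h^2(|y_*|^2+t^2).\tag{8}$$
Since $A_1$ is positive definite, $A_t(y_0)\simeq h^2t^3$ for $t\ge1$. Put $\Phi(t)=t\operatorname{Re}\alpha-A_t(y_0)$. For a large constant $b$ we have $\Phi(b/h)\le0$, while the maximum $\Phi(t_*)$ over $[0,b/h]$ is at least $c/h$.

Let $\psi\ge0$ be a smooth function supported in the unit ball, with $\psi(0)=1$. Let $\phi_0(x')$ be a normalized Gaussian. Put
$$v=\psi\big(h^{-J}(y-y_0)\big)\phi_0(x'),\qquad u=e^{-\Phi(t_*)}\int_0^{b/h}e^{t\alpha}S(t)v\,dt.$$
Fix $J\ge2$ so large that $A_t(y)=A_t(y_0)+O(1)$ on $\operatorname{supp}v$ for $0\le t\le b/h$. Each seminorm of $e^{t\alpha}S(t)v$ is then $O(h^{-C}e^{\Phi(t)})$. So $u$ is moderate, and
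$$(Q^w-\alpha)u=e^{-\Phi(t_*)}\big(v-e^{b\alpha/h}S(b/h)v\big)$$
is negligible.

It remains to show that $u$ is not negligible. By the fibre description of $S(t_*)$,
$$\|u(e^{t_*M}y_0,\cdot)\|=\Big\|\int_{-t_*}^{b/h-t_*}e^{r\alpha}(S(r)v)(y_0,\cdot)\,dr\Big\|.$$
By (8), the integrand vanishes unless $r=o(1)$. For such $r$ it equals
$$\psi\big(h^{-J}(e^{-rM}y_0-y_0)\big)\,(\phi_0+o(1))\qquad\text{in }L^2(dx').$$
The scalar factor is nonnegative, and it is at least $1/2$ for $|r|\le h^J$. So the norm is at least $ch^J$. ∎

### The remaining forms of type (C)

**Proposition 8.** *If $0\ne\{A,B\}\in\mathbb RA+\mathbb RB$ and $\Sigma(Q)\ne\emptyset$, then $Q$ is equivalent to a form of type (D).*

*Proof.* Multiply $Q$ by a constant so that $\{B,A\}=2A$. Then $[Q^w,Q^{w*}]=4A^w$. For a normalized quasimode,
$$0\le\|(Q^w-\alpha)^*u\|^2=4\operatorname{Re}\alpha+O(h^\infty).$$
By Proposition 6(a), $\Lambda$ is positive.

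Let $E_\mu$ be the sum of the generalized eigenspaces of $K$ whose eigenvalues have real part $\mu$. It is invariant under conjugation, and it is orthogonal to $E_{\mu'}$ unless $\mu+\mu'=0$. From $[K,N]=2N$ we get $NE_\mu\subset E_{\mu+2}$ and $F_Q=e^{-N/2}Ke^{N/2}$. Positivity of $\Lambda$ therefore says that $(e^{-N}w|w')$ is positive definite on $\bigoplus_{\mu>0}E_{-\mu}$.

Let $0\ne w\in E_{-\mu}$ with $\mu>0$. Then $(N^kw|w)=0$ unless $k=\mu$. So $\mu$ is an integer and $\gamma=((-N)^\mu w|w)>0$. If $\mu\ge3$, the Gram matrix of $w$ and $-Nw$ is
$$\gamma\begin{pmatrix}1/\mu!&1/(\mu-1)!\\1/(\mu-1)!&1/(\mu-2)!\end{pmatrix},$$
which has negative determinant. If $\mu=2$, take $w$ real; then $iNw$ is real and $\gamma=(Nw|Nw)=0$. Both are impossible.

Hence $E=E_{-1}\oplus E_0\oplus E_1$. The map $N$ vanishes on $E_0\oplus E_1$, and $(Nw|w)\le0$ on $E_{-1}$. By (4), $A\ge0$. ∎

## 6. Types (V1), (V2) and (L)

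**Lemma 9.** *Let $x,\xi$ be a canonical pair commuting with a set of parameters of $Q$, one of which is $y$. Suppose that $Q=a(x,y)\,\ell+G$, where*

- *$a$ is linear and $|a(x,y)|\ge c(|x|+|y|)$ with $c>0$;*
- *$\ell$ is a real linear form commuting with the parameters, and $\ell-\xi$ and $G$ do not depend on $\xi$;*
- *for each value of the parameters, the operator $\operatorname{Im}(\bar aG^w)$ in the remaining variables is either $\ge0$ for all $x$ or $\le0$ for all $x$.*

*Then $\Sigma(Q)=\emptyset$.*

*Proof.* Suppose $\alpha\in\Sigma(Q)$. Freeze the parameters by Lemma 2, with $|y|\ge h^C$. We obtain moderate unit vectors $u$ such that $f=(Q^w-\alpha)u$ is negligible. Write $|\cdot|$ for the norm in the variables other than $x$. Dividing the equation by $a$ gives
$$\tfrac12\partial_x|u|^2=\operatorname{Im}\langle a^{-1}G^wu,u\rangle+O\big(|a|^{-1}(|u|+|f|)|u|\big).$$
The first term on the right has a fixed sign. Gronwall's inequality, starting from the appropriate end of the line, gives
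$$|u(x)|\le C|y|^{-1}\int(1+|x/y|)^C(1+|s/y|)^C|f(s)|\,ds.$$
So $(1+|x|)^{-C-1}u=O(h^\infty)$ in $L^2$. Since $u$ is moderate, the Cauchy–Schwarz inequality gives $\|u\|=O(h^\infty)$, a contradiction. ∎

**Proposition 10.** *If $Q$ is of type (V1) or (V2), then $\Sigma(Q)=\emptyset$.*

*Proof.* In type (V1), consider the Poisson pairing between the real planes $\operatorname{span}(\operatorname{Re}w_j,\operatorname{Im}w_j)$, $j=1,2$. Note that $Q\ne0$ wherever $w_1w_2\ne0$. If the pairing is zero, apply Lemma 1(a). If it has rank one, then
$$Q=a_1(x,y)\xi+a_2(x,y)y'$$
with parameters $y,y'$, and $\operatorname{Im}(\bar a_1a_2)$ is definite. So Lemma 9 applies.

Lemma 9 also covers type (V2) with $\{y_1,y_2\}=0$. There $a=\tau x_1+y_2$, $G=x_1y_1$ and $\operatorname{Im}(\bar aG)=-(\operatorname{Im}\tau)x_1^2y_1$.

In the remaining cases $Q=a_1(x_1,x_2)\xi_1+a_2(x_1,x_2)\xi_2$ in suitable coordinates. For (V2) we have $a_1=\tau x_1+x_2$ and $a_2=\gamma x_1$ with $\gamma\in\mathbb R\setminus0$. In both types $g=\operatorname{Im}(\bar a_1a_2)$ is nonzero and semidefinite, and $x_1a_2-x_2a_1$ has no zero in $\mathbb R^2\setminus0$.

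So in polar coordinates $a\cdot\nabla=q(\theta)\partial_\theta+p(\theta)\,r\partial_r$, where $q$ has no zeros and $r^2\operatorname{Im}(\bar pq)=g$. With $R=(x_1\xi_1+x_2\xi_2)^w=-i(r\partial_r+1)$,
$$iq^{-1}(Q^w-\alpha)=\partial_\theta+i(p/q)R+c(\theta).$$
The function $b=\operatorname{Re}(ip/q)$ has a fixed sign and nonzero mean. Choose $\rho\in\mathbb R$ and a real periodic $\varphi$ with $\varphi'=\rho b+\operatorname{Re}c$. Conjugation by $e^\varphi$ turns the operator above into $b(R-\rho)$ plus a skew-symmetric operator that commutes with $R$.

Let $u$ be a quasimode. Pair the equation for $e^\varphi u$ with $(R-\rho)e^\varphi u$ and take real parts. This gives $\int|b|\,|(R-\rho)u|^2=O(h^\infty)$. Since $|g|\le Cr^2|b|$ and $u$ is moderate, $g(R-\rho)u=0$ in $\mathcal M$. By Lemma 1, $Ru=\rho u$. This contradicts Rule 1. ∎

**Proposition 11.** *Let $Q$ be of type (L) and not equivalent to a form of type (D) or (C). If $F_A$ has a Jordan block of size 4, then $\Sigma(Q)=\mathbb C\setminus(-\infty,\nu]$. Otherwise $\Sigma(Q)=\emptyset$.*

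*Proof.* The form $A$ has exactly one negative square. By Hörmander's classification [H, Theorem 21.5.3], in suitable symplectic coordinates
$$A=A_0(z)+|p|^2+q,\qquad A_0=\sum\mu_j(x_j^2+\xi_j^2),\quad\mu_j>0,$$
where $q$ is one of
$$\gamma x\xi,\qquad x^2+t\xi,\qquad -t^2.$$
Here $z$ denotes the variables of $A_0$, and $(x,\xi)$ is a further canonical pair. The variable $t$ and the components of $p$ are position variables from further distinct pairs. A Jordan block of size 4 occurs exactly in the second case, and then $\nu=\sum\mu_j$. In the first case we may assume $\gamma=1$.

The form $\ell$ vanishes on the radical of $A$, since otherwise $A\ge0$. So $\ell$ is a combination of the variables displayed above. Let $\ell'(z)$ be its $z$-part. Since $\{A,y\}=0$, the form $y$ commutes with all the displayed variables.

In the first two cases put $m=\partial_\xi A$, which is $x$ or $t$ respectively. Suppose that $\ell$ does not involve $\xi$. Then $A\ge0$ on $\{\ell=0\}$ forces $\ell\in\mathbb Rm$, and so $\{A,B\}\in\mathbb RB$, which is excluded. We may therefore scale $\ell$ and $y$ so that $\partial_\xi\ell=1$. Then
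$$Q=(m+iy)\ell+G,\qquad G=A-m\ell.$$
The form $G$ is independent of $\xi$ and equals $A$ on $\{\ell=0\}$. So $G\ge0$.

**Case $q=x\xi$.** Lemma 9 applies with $a=x+iy$.

**Case $q=x^2+t\xi$.** The forms $t,y$ are independent, since otherwise a multiple of $Q$ would have real part $G\ge0$. Put $w=t+iy$. Completing squares gives
$$G=(x-\gamma't)^2+A_0(z-tz_0)+g(t,p),\qquad g\ge0.$$
Hence $G^w\ge(x-\gamma't)^2+\nu$. For real $\alpha\le\nu$,
$$-\operatorname{Im}\langle(Q^w-\alpha)u,ywu\rangle=\langle(G^w-\alpha)yu,yu\rangle\ge\|(x-\gamma't)yu\|^2.$$
By Lemma 1, $\alpha\notin\Sigma(Q)$.

Now let $\beta=\alpha-\nu\notin(-\infty,0]$. Write $\ell'=\sum(\gamma_ja_j+\bar\gamma_ja_j^*)$ with $a_j=(x_j+i\xi_j)/\sqrt2$. Then
$$A_0^w+iy\ell'=\sum2\mu_j\Big(a_j^*+\frac{iy\gamma_j}{2\mu_j}\Big)\Big(a_j+\frac{iy\bar\gamma_j}{2\mu_j}\Big)+\nu+y^2\sum\frac{|\gamma_j|^2}{2\mu_j}.$$
The right-hand factors annihilate a shifted Gaussian $\phi_y$, which depends smoothly on $y$. Take a basis $c$ of $\operatorname{span}(t,y,p)$ as parameters. On functions $v(x,c)\phi_y$, the operator $Q^w-\alpha$ acts as
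$$wD_x+x^2-\beta+r(x,c),$$
where $r$ is a polynomial that vanishes at $c=0$.

Choose $c_0$ with $w(c_0)=i$ if $\beta>0$, and with $w(c_0)=1-\beta$ if $\beta\notin\mathbb R$. For $c'$ near $c_0$, the function $s\mapsto\operatorname{Im}\big((s^2-\beta)/w(c')\big)$ has two simple real zeros. Let $s_0(c')$ be the one at which it decreases. Put
$$u_h=\psi(c/h)\,\chi(x)\,\phi_y\,\exp\Big(-\frac i{w(c)}\int_{s_0(c/h)}^x\big(s^2-\beta+r(s,c)\big)\,ds\Big).$$
Here $\chi$ is a cutoff with small support, equal to 1 near $s_0(c_0)$, and $\psi\neq0$ is a cutoff supported sufficiently close to $c_0$. On the support, the exponential is $O(e^{-\varepsilon(x-s_0)^2/h})$, and it equals 1 at $x=s_0$. So $u_h$ is moderate and not negligible. The only error comes from $\chi'$ and is exponentially small. Thus $\alpha\in\Sigma(Q)$.

**Case $q=-t^2$.** Here $\ell'\ne0$, since otherwise $\{A,B\}=0$. Scale $\ell$ so that $\max\ell'^2/A_0=1$. Then $A_0-\ell'^2$ is nonnegative and has a one-dimensional radical, on which $\ell'\neq0$. So there is a canonical pair $x,\xi$ in the $z$-space with
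$$\ell'=\xi,\qquad A_0=\xi^2+A_1,$$
where $A_1$ is independent of $\xi$ and $A_1\ge\varepsilon x^2$ for some $\varepsilon>0$.

Put $s=\ell-\ell'$ and $g=|p|^2-t^2$. The condition $A\ge0$ on $\{\ell=0\}$ gives $g\ge-s^2$. In particular $s$ is a nonzero linear form. After rescaling $y$,
$$Q^w=D_x^2-2iy(D_x+s)+A_1^w+g.$$

Suppose $\alpha\in\Sigma(Q)$. Freeze $t,p,y$ by Lemma 2, in such a way that
$$y\ne0,\qquad|2ys+\operatorname{Im}\alpha|\ge h^C.\tag{9}$$
Since $Q$ is even, we may assume $y>0$. We have moderate unit vectors $u$ such that $f=(Q^w-\alpha)u$ is negligible. Put $R=1+|s|$.

*A decay estimate.* Let $\chi(x)$ be nondecreasing, with $0\le\chi\le1$. In $\operatorname{Re}\langle f,\chi^2u\rangle$, the term $-2iyD_x$ contributes $2y\int\chi\chi'|u|^2\ge0$. Hence
$$\int(\varepsilon x^2-s^2-|\alpha|)\,\chi^2|u|^2\le\|\chi'u\|^2+\|f\|.\tag{10}$$
Taking $\chi=1$ gives $\|xu\|\le CR$. Next take $\chi_k(x)=\chi(x-C_1R-k)$, where $\chi$ rises from 0 to 1 on $[0,1]$ and $C_1$ is large. Then (10) gives
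$$\|\chi_ku\|^2\le\theta_k\big(\|\chi_{k-1}u\|^2+\|f\|\big),$$
where $\theta_k\le\frac12$ is independent of $h$ and $\theta_k\to0$. Therefore $\chi_ku$ is negligible for $k=\lceil\log(1/h)\rceil$.

*Conjugation.* With this $k$ and a large constant $M$, put
$$\delta=\min(y,M/R),\qquad v=e^{\delta x}(1-\chi_k)u.$$
The weight is $O(h^{-M})$ on the support, so $v$ is moderate. Also $\|v\|$ is bounded below, because $\|xu\|\le CR$. Normalize $v$. Then
$$\big(D_x^2-2i(y-\delta)D_x-2iys+A_1^w+g+\delta(2y-\delta)-\alpha\big)v$$
is negligible. Pair it with $v$.

If $\delta=y$ along a subsequence, the imaginary part gives $2ys+\operatorname{Im}\alpha=O(h^\infty)$, contradicting (9). So $\delta=M/R<y$ for small $h$. With $a=1+|\alpha|$ and $e=\|D_xv\|$, the real and imaginary parts give
$$e^2\le s^2+a-\delta y,\qquad y|s|\le(y-\delta)e+a.$$
The first inequality implies $M^2/R^2\le\delta y\le aR^2$. For large $M$ it follows that $|s|\ge1$, and hence $\delta|s|\ge M/2$. There are two possibilities.

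- If $\delta y\ge a$, then $e\le|s|$, and so $\delta|s|\le a$.
- If $\delta y<a$, then $e\le|s|+a/|s|$, and so $\delta|s|\le a+ay/|s|\le a+2a^2/M$.

Both are impossible for large $M$. So $\Sigma(Q)=\emptyset$. ∎

## 7. End of the proofs

The first assertion of Theorem B was proved in §4, and (1) in §2. Rules 1 and 2 were proved in §5. Rule 3 is contained in Proposition 11. Rule 4 follows from Propositions 8, 10 and 11. This proves Theorem B.

For the converse in Theorem A, it suffices to find, for each admissible $Q$, one $\alpha$ for which $L_{Q,\alpha}$ is solvable. The hypotheses of each rule are invariant under $Q\mapsto\bar Q$. For every $\varepsilon>0$, the set $\mathcal E(\lambda)$ is covered by discs of radii $\varepsilon(1+|k|)^{-n-1}$, $k\in\mathbb N^n$, so it has length zero. Under Rule 1 or Rule 2, almost every purely imaginary $\alpha$ therefore works. Under Rule 3 or Rule 4, $\alpha=0$ works. ∎
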